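# Algebraic Poincaré complexes and 5-manifolds with fundamental group of odd order

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be any finite group of odd order. We classify the closed $5$-manifolds with fundamental group $G$, with no restriction on $\pi_2$ or on $w_2$. For trivial $G$ this is the theorem of Smale and Barden.

The main invariant is the chain complex of the universal cover, together with its duality map and $w_2$. We show that every algebraic complex of this kind comes from a smooth manifold, and that every equivalence between two of them comes from a homotopy equivalence. It comes from a diffeomorphism precisely when it is simple and the $\rho$-invariants agree.

We also determine when Poincaré duality can be written as the identity, up to sign, on all six terms of the complex.

## Introduction

A realization problem asks which algebraic complexes over $\mathbb Z[G]$ come from geometry. Mannan's thesis [M1] studies this for $2$-complexes, where it is Wall's D(2) problem, and for closed $5$-manifolds. The D(2) problem now has counterexamples with infinite fundamental group [O], [BBMN], [I]. For finite groups it appears to be open, and we do not settle it.

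Our subject is the $5$-dimensional problem. Chapter 4 of [M1] represents the chain complex of a $5$-manifold by an algebraic $2$-complex, joined to its dual by a bilinear form. This raises three questions. Which complexes occur? How much of the manifold do they determine? When can the duality map be made the identity? We answer all three when $G$ has odd order.

In §1.1 we define *algebraic Poincaré $5$-complexes* $\mathcal C=(C,\phi,w)$ and *isometries* between them. For a manifold $M$, the complex $\mathcal C(M)$ consists of $C_*(\tilde M)$, its duality map, and $w_2$.

**Theorem A.** *Every algebraic Poincaré $5$-complex over $\mathbb Z[G]$ is isometric to $\mathcal C(M)$ for some closed smooth $5$-manifold $M$. If the complex is simple, the isometry may be taken to be simple.*

**Theorem B.** *Let $f:\mathcal C(M)\to\mathcal C(M')$ be an isometry.*

*(i) $f$ is induced by a homotopy equivalence.*

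*(ii) $f$ is induced by a diffeomorphism if and only if $f$ is simple and $\rho(M)=\rho(M')$.*

*(iii) As $M$ runs through the manifolds realizing a given simple complex by a simple isometry, the values $\rho(M)$ fill exactly $|G^{ab}|$ cosets of the multisignature lattice $\Sigma(G)$.*

**Theorem C.** *A complex $(C,\phi,w)$ is isometric to one given by an algebraic $2$-complex and a skew-symmetric form (§1.4) if and only if $w$ vanishes on the torsion of $H_2(C)$.*

The normal form in Theorem C is the anti-self-duality of [M2], where an obstruction to it was found.

The simply connected case is due to Smale [S] and Barden [Ba], and we use Barden's theorem. Wall classified fake lens spaces [W3, §14E]. Ottenburger [Ot] treats cyclic groups of odd order, for a family of manifolds with torsion free $\pi_2$ and trivial action. Under the same hypothesis on $\pi_2$, Hambleton and Su [HS] treat the group of order $2$. Kreck and Su [KS] have results for free groups. Here $G$ need not be abelian, and $\pi_2$ is an arbitrary module.

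Algebraic Poincaré complexes and formations are taken from Ranicki [R]. The comparison of manifolds by bordism over an auxiliary space is Kreck's method [K], and separating the prime $2$ by a transfer is standard. Our auxiliary space is built directly from the chain complex, so that maps into it are the same as chain maps. At odd primes its fifth homology is the group of symmetric duality classes. At the prime $2$ we can pass to the universal cover.

Chapter 1 is algebraic and proves Theorem C. Chapter 2 contains the bordism calculation, and Chapter 3 deduces Theorems A and B.

The following conventions hold throughout.

- $G$ is a finite group of odd order, and $\Lambda=\mathbb Z[G]$.
- Tensor products are over $\mathbb Z$, with the diagonal action. We identify $\mathrm{Hom}_\Lambda(L,\Lambda)$ with $L^*=\mathrm{Hom}_{\mathbb Z}(L,\mathbb Z)$.
- A *finite complex* is a bounded complex of finitely generated free modules, zero in negative degrees.
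- The letters $M,M'$ denote closed, connected, oriented, smooth $5$-manifolds with fundamental group identified with $G$. Maps between them respect this identification.

Orientability and smoothability cost nothing, since $H^1(M;\mathbb Z/2)=H^4(M;\mathbb Z/2)=0$.

# Chapter 1. Algebraic Poincaré 5-complexes

We set up the invariant, recall what we need from the literature, and prove Theorem C.

## §1.1 Definitions

For a finite complex $C$ over $\Lambda$, put $E(C)=(C\otimes C)_G$. Let $t$ be the involution $x\otimes y\mapsto(-1)^{|x||y|}y\otimes x$.

Slant product identifies $H_5(E(C))$ with the group of homotopy classes of chain maps $C^{5-*}\to C$. Then $t$ becomes transposition, and $f_*\phi$ becomes $f\phi f^*$. Forgetting the action of $G$ corresponds to the norm map $E(C)\to C\otimes C$.

Suppose that $H_0(C)$ is identified with $\mathbb Z$, that $H_1(C)=0$, and that $\phi:C^{5-*}\to C$ is a chain equivalence. Write $\pi=H_2(C)$. The homology of $C$ in degrees $0,\dots,5$ is
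$$\mathbb Z,\quad 0,\quad \pi,\quad \pi^*,\quad 0,\quad \mathbb Z .$$
Let $H^i(C)$ denote the cohomology of the underlying complex of abelian groups. The isomorphism
$$\phi^{-1}:\mathrm{Tor}(\pi)\to\mathrm{Tor}(H^3(C))=\mathrm{Hom}(\mathrm{Tor}(\pi),\mathbb Q/\mathbb Z)$$
defines the nonsingular *linking form* $b$ on the torsion subgroup $\mathrm{Tor}(\pi)$.

**Definition 1.1.1** An *algebraic Poincaré $5$-complex* is a triple $\mathcal C=(C,\phi,w)$, with $C$ and $\phi$ as above and $w:\pi\to\mathbb Z/2\subset\mathbb Q/\mathbb Z$ a $G$-invariant homomorphism, such that
$$t\phi=\phi,\qquad b(x,x)=w(x)\quad\text{for all }x\in\mathrm{Tor}(\pi).$$
It is *simple* if $C$ is based and $\phi$ is a simple equivalence. An *isometry* $f:\mathcal C\to\mathcal C'$ is a homotopy class of chain equivalences which is the identity on $H_0$ and satisfies $f_*\phi=\phi'$ and $w'f_*=w$.

As $w$ is additive, $b$ is skew-symmetric.

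For a manifold $M$, let $\phi_M$ be the image of $[M]$ under a diagonal approximation, and let $w$ be evaluation of $w_2(\tilde M)$. This gives a simple complex $\mathcal C(M)$. The relation $b(x,x)=w(x)$ is due to Wall [W1].

## §1.2 The simply connected case

In this section we work over $\mathbb Z$.

**Lemma 1.2.1** *Isometries $\mathcal C\to\mathcal C'$ correspond bijectively to isomorphisms $\theta:\pi\to\pi'$ preserving $b$ and $w$.*

Proof: Let $D,D'$ be complexes whose homology has the shape displayed in §1.1. Each is equivalent to a sum of resolutions of its homology groups. So the group of homotopy classes of maps $D\to D'$ is the sum of the $\mathrm{Hom}(H_iD,H_iD')$ and of
$$\mathrm{Ext}(H_2D,H_3D')=\mathrm{Ext}(H_2D,\mathbb Z)\otimes H_3D'.$$
The last summand is the off-diagonal block of the induced map $H^3(D')\to H^3(D)$.

Hence a homotopy class is determined by its effect on $H_0,H_2,H^3,H_5$. These effects may be prescribed freely, subject to one condition: on the torsion of $H^3$, the map must be $\mathrm{Ext}(-,\mathbb Z)$ of the map on $H_2$.

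Apply this to maps $C'^{\,5-*}\to C'$. The effects on $H^3$ and $H_5$ are determined by the effects of the transpose on $H_2$ and $H_0$. So a $t$-invariant class is determined by the two maps $H^5(C')\to H_0(C')$ and $H^3(C')\to H_2(C')$.

An isometry $f$ inducing $\theta$ must act as $\phi^{-1}\phi'$ on $H^5$, which fixes it on $H_5$. It must act as $\phi^{-1}\theta^{-1}\phi'$ on $H^3$. This proves uniqueness.

Conversely, these prescriptions satisfy the condition on torsion exactly when $\theta$ preserves $b$. They then define a chain equivalence $f$. The $t$-invariant classes $f_*\phi$ and $\phi'$ agree on $H^5$ and $H^3$, so they are equal. $\Box$

**Theorem 1.2.2** (Barden [Ba]; see also [W1]) *Let $\pi$ be a finitely generated abelian group, $b$ a nonsingular form on its torsion, and $w:\pi\to\mathbb Z/2$ a homomorphism with $b(x,x)=w(x)$ on the torsion. Then $(\pi,b,w)$ is realized by a closed, oriented, simply connected smooth $5$-manifold. Every isomorphism between the triples of two such manifolds is induced by an orientation preserving diffeomorphism.*

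**Corollary 1.2.3** *Over $\mathbb Z$, every algebraic Poincaré $5$-complex is realized by a simply connected manifold, and every isometry between the complexes of two such manifolds is induced by a diffeomorphism.* $\Box$

## §1.3 Surgery groups

We use Wall's surgery obstruction and realization theorems [W3], together with the following facts.

**(L1)** $L_5^h(\Lambda)=L_5^s(\Lambda)=0$ [B1].

**(L2)** The kernel of the multisignature on $L_6^s(\Lambda)$ is $L_6(\mathbb Z)=\mathbb Z/2$ [B2], [W2]. Its image $\Sigma(G)$ is a lattice of rank $(c-1)/2$, where $c$ is the number of conjugacy classes of $G$.

**(L3)** A nonsingular quadratic formation representing $0$ in $L_5^h(\Lambda)$ is stably isomorphic to a boundary [R, §5]. Equivalently, after a trivial formation is added, its two lagrangians have a common lagrangian complement.

## §1.4 Skew forms

Let $A=(A_2\to A_1\to A_0)$ be an algebraic $2$-complex, meaning a finite complex with $H_0=\mathbb Z$ and $H_1=0$. Put $J=H_2(A)$.

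The norm identifies the $4$-cycles of $E(A)$ with $(J\otimes J)^G$, that is, with the $G$-invariant bilinear forms on $J^*$. Let $\beta$ be such a form with $t\beta=-\beta$.

Put $A^\#_r=A_{5-r}^*$, with differentials signed so that the identity element $\tau\in(A^\#\otimes A)_G$ is a cycle. Joining $A^\#$ to $A$ by $\beta$ gives the complex
$$(A,\beta):\qquad A_0^*\to A_1^*\to A_2^*\xrightarrow{\ \beta\ }A_2\to A_1\to A_0 .$$
Here $d\tau=\beta$, so $\phi_\beta=\tau+t\tau$ is a cycle. As a chain map, $\phi_\beta$ is $\pm1$ on each of the six terms.

We have $\pi=\mathrm{coker}(\beta:J^*\to J)$. If $x\in\pi$ is represented by $\beta(\xi)/n$, then $b(x,x)=\pm\beta(\xi,\xi)/n^2=0$. So the possible maps $w$ are exactly the invariant homomorphisms vanishing on torsion. This proves the "only if" part of Theorem C.

For the converse, suppose that $b(x,x)=0$ for all $x$. By duality we may assume that $C$ lies in degrees $0,\dots,5$.

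**Lemma 1.4.1** *The class $\phi$ is represented by a $t$-invariant cycle.*

Proof: The classes with such a representative form a subgroup, and this contains $2\phi=\phi+t\phi$.

The nonsingular alternating form $b$ is a sum of hyperbolic planes on groups $(\mathbb Z/n)^2$. So $(\pi,b)$ is realized over $\mathbb Z$ by some skew-symmetric integer matrix $\beta_0$. By Lemma 1.2.1 (with $w=0$), the norm of $\phi$ is the image of the invariant cycle $\phi_{\beta_0}$ under a chain map over $\mathbb Z$. Projecting to $E(C)$, we obtain an invariant cycle representing $|G|\phi$. As $|G|$ is odd, the lemma follows. $\Box$

Let $A=C_{\le2}$ and $D=C/A$. Write the invariant cycle as $\psi+t\psi$, with $\psi\in(C_{\ge3}\otimes C_{\le2})_G$. The cycle condition says that $\psi$ is a chain map $A^\#\to D$ and that $\beta=d_3\psi_3$ is skew.

Thus $(1,\psi):(A,\beta)\to C$ is a chain map taking $\phi_\beta$ to $\phi$. It suffices to arrange that $\psi$ is an isomorphism.

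**Lemma 1.4.2** *After replacing $C$ by an equivalent complex, we may assume that $\psi_5$ and $\psi_4$ are isomorphisms.*

Proof: Let $A'$ be the part of $C^{5-*}$ in degrees $\le2$. The transpose $\psi^*:A'\to A$ is an isomorphism on $H_0$, and $H_1(A')=0$. Choose $i:A_{\le1}\to A'$ so that $\psi^*i$ is the identity on $H_0$.

The cone of $i$ is equivalent to a stably free module $U$ in degree $2$. Adding to $C$ a summand $\Lambda^r\xrightarrow{1}\Lambda^r$ in degrees $3,2$, we may suppose that $U$ is free. Then $i$ extends to an equivalence
$$e:A''=(U\to A_1\to A_0)\longrightarrow A'.$$
By exactness of $A$, the map $\psi^*e$ is homotopic to one which is the identity in degrees $0$ and $1$. Let $\psi'':A^\#\to A''^{\#}$ be the transpose of this latter map.

Let $c:A''^{\#}\to D$ be a homotopy inverse to the transpose of $e$. Form $C''$ by attaching $A''^\#$ to $A$ along $d_3c$, so that $(1,c):C''\to C$ is an equivalence.

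We have $c\psi''=\psi+d\chi$, for some $\chi$ of degree $6$ in $(C_{\ge4}\otimes C_{\le2})_G$. Therefore $d_3c\psi''_3=\beta$. So $\psi''+t\psi''$ is a cycle, and it maps to $\psi+t\psi+d(\chi+t\chi)$. $\Box$

Proof of Theorem C: The duality map is now an isomorphism in degrees $0,1,4,5$. Its part in degrees $2,3$ is therefore an equivalence of two-term complexes, whose cone is a short exact sequence
$$0\to C_2^*\xrightarrow{(d_3^*,\,\psi_3)}C_3^*\oplus C_3\to C_2\to0 .$$
Let $L$ be the image of $C_2^*$. It is a free direct summand of half rank.

The hyperbolic hermitian form on $C_3^*\oplus C_3$ restricts on $L$ to $\beta+\beta^*=0$. Its quadratic refinement also vanishes on $L$, because $a\mapsto a+\bar a$ is injective on $\Lambda/\{a-\bar a\}$. So the lagrangians $C_3$ and $L$ give a nonsingular quadratic formation.

Adding $\Lambda^r\xrightarrow{1}\Lambda^r$ to $C$ in degrees $3,2$ adds a trivial formation. By (L1) and (L3), we may therefore assume that $C_3$ and $L$ have a common lagrangian complement.

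Being complementary to $C_3$, this is the graph of a skew-hermitian map $\chi:C_3^*\to C_3$. Being complementary to $L$ means that $\psi_3-\chi d_3^*$ is an isomorphism.

As an element of $(C_3\otimes C_3)_G$, the map $\chi$ is $t$-invariant, owing to the sign in $t$. Adding $\pm d\chi$ to our cycle replaces $\psi_3$ by $\psi_3-\chi d_3^*$, and leaves $\psi_4,\psi_5$ unchanged. Now $\psi$ is an isomorphism. $\Box$

# Chapter 2. Bordism

Fix $\mathcal C=(C,\phi,w)$. We construct a bordism group in which all manifolds realizing $\mathcal C$ can be compared. The outcome is Proposition 2.4.1.

## §2.1 The space $Q$

Let $\Gamma C$ be the simplicial $\Lambda$-module corresponding to $C$ under the Dold–Kan equivalence. The augmentation gives a map $\Gamma C\to\mathbb Z$. The preimage $S$ of $1$ is a Kan complex with an action of $G$. Put
$$\tilde Q=EG\times|S|,\qquad Q=\tilde Q/G .$$

The Dold–Kan adjunction provides a chain map $u:C_*(\tilde Q)\to C$ with the following property. For a free $G$-CW complex $Z$, the assignment $g\mapsto ug_*$ is a bijection between

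- equivariant homotopy classes of maps $Z\to\tilde Q$, and
- homotopy classes of augmentation preserving chain maps $C_*(Z)\to C$.

The same is true with the action forgotten. As a space, $S$ is a translate of a simplicial abelian group, so
$$\tilde Q\simeq K(\pi,2)\times K(\pi^*,3)\times K(\mathbb Z,5).$$

Since $|G|$ is odd, $w$ is a class in $H^2(Q;\mathbb Z/2)=\mathrm{Hom}_G(\pi,\mathbb Z/2)$. Let $B$ be the homotopy pullback of
$$Q\xrightarrow{\ w\ }K(\mathbb Z/2,2)\xleftarrow{\ w_2\ }BSO .$$
The fibre of $B\to Q$ is $B\mathrm{Spin}$, which is $3$-connected.

Let $\Omega$ be the bordism group of closed $5$-manifolds with a normal $B$-structure. Define $\tilde\Omega$ in the same way from $\tilde Q$. If $N$ is oriented and $H^1(N;\mathbb Z/2)=0$, a $B$-structure on $N$ is determined by a map $g:N\to Q$ with $g^*w=w_2(N)$.

An isometry $f:\mathcal C(M)\to\mathcal C$ therefore gives a map $g_f:M\to Q$ and a class $[M,f]\in\Omega$. On $\pi_i$ for $i\ge2$, the map $g_f$ is the Hurewicz homomorphism of $\tilde M$ followed by $f_*$. As $\tilde M$ is simply connected, $\pi_3(\tilde M)\to H_3(\tilde M)$ is onto. Hence $g_f$ is $3$-connected.

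Let $\Delta$ be the diagonal, and define
$$\delta:\Omega\longrightarrow H_5(Q)\xrightarrow{(u\otimes u)\Delta}H_5(E(C)).$$
By naturality, $\delta[M,f]=\phi$.

## §2.2 Odd primes

Write $R=\mathbb Z[\tfrac12]$.

**Lemma 2.2.1** *The map $(u\otimes u)\Delta$ is an isomorphism from $H_5(Q;R)$ onto the $t$-invariant part of $H_5(E(C))\otimes R$.*

Proof: Let $D$ be the image of the idempotent $(1+t)/2$ on $C\otimes C\otimes R$. It is a complex of projective $R[G]$-modules, and $H_5(D_G)$ is the $t$-invariant part in question. Put
$$s=\tfrac12(1+t)(u\otimes u)\Delta:C_*(\tilde Q;R)\to D .$$
As $\Delta$ is equivariantly homotopy commutative, it is enough to show that $s$ induces an isomorphism on $H_5$ of the coinvariants.

Let $p$ be an odd prime, and let $V=\bigoplus_{i>0}H^i(C;\mathbb F_p)$. This lies in degrees $2,3,5$. We have
$$H^*(D;\mathbb F_p)=\mathbb F_p\oplus V\oplus\mathrm{Sym}^2V,$$
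with the symmetric square taken in the graded sense. The map $s^*$ is given by $u^*$ and cup products.

Now use Cartan's calculation of the cohomology of Eilenberg–Mac Lane spaces [C]. The space $u^*V$ is spanned by the fundamental classes of the factors of $\tilde Q$ and their higher Bocksteins. All other algebra generators of $H^*(\tilde Q;\mathbb F_p)$ have degree at least $2p+1\ge7$. So in degrees $\le6$ this algebra is free graded commutative on $V$.

Cubic monomials begin in degree $6$. Hence $s^*$ is bijective in degrees $\le5$ and injective in degree $6$.

The cone of $s$ thus has no mod $p$ homology in degrees $\le6$, for any odd $p$. Its homology groups are finitely generated over $R$, so it is exact in degrees $\le6$. It is a complex of projectives, bounded below, so its coinvariants are also exact in these degrees. $\Box$

Let $Y$ be a K3 surface. It is simply connected and spin, with signature $-16$. The group $\Omega_1(B)$ is an extension of $G^{ab}$ by a group of order at most $2$, so its odd part is $G^{ab}$. Multiplying by $Y$ gives a homomorphism
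$$\kappa:G^{ab}\to\Omega .$$
The class $\kappa(x)$ is represented by $S^1\times Y$, mapping to $Q$ through a loop representing $x$. In particular, $\delta\kappa=0$.

**Lemma 2.2.2** *The map $\Omega\otimes R\to H_5(Q;R)$ is onto, and its kernel is the image of $\kappa$.*

Proof: The map $B\to Q\times BSO$ is a principal $K(\mathbb Z/2,1)$-fibration, so it is an $R$-homology equivalence. Hence $\Omega\otimes R=\Omega_5^{SO}(Q)\otimes R$.

In degrees $\le5$, the group $\Omega^{SO}_*\otimes R$ is generated by the point and $Y$. The Atiyah–Hirzebruch spectral sequence therefore has two terms in total degree $5$. These are $H_5(Q;R)$ and $H_1(Q;R)\otimes[Y]$. The only possible differential on the first lands in the bordism of a point, which splits off, so it vanishes. $\Box$

## §2.3 The $\rho$-invariant

We recall the definition [AS], [W3]. Let $W$ be a compact oriented $6$-manifold over $BG$, and $\alpha$ an irreducible unitary representation of $G$. Let $\mathrm{sign}_\alpha(W)$ be the signature of the skew-hermitian intersection form on $H_3(W;\alpha)$. It vanishes for closed $W$, because $\Omega_6^{SO}(BG)$ is finite.

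If $N$ is a closed oriented $5$-manifold over $BG$, then $nN=\partial W$ for some $n>0$. Put
$$\rho_\alpha(N)=\mathrm{sign}_\alpha(W)/n,\qquad \rho(N)=(\rho_\alpha(N))_\alpha .$$
By Novikov additivity this is well defined. If $\partial W=N\sqcup-N'$, then
$$\rho_\alpha(N)-\rho_\alpha(N')=\mathrm{sign}_\alpha(W).\tag{1}$$
So $\rho$ modulo $\mathbb Z$ is a homomorphism on $\Omega_5^{SO}(BG)$, and hence on $\Omega$.

**Lemma 2.3.1** *If $x\ne0$ in $G^{ab}$, then $\rho(\kappa(x))$ is nonzero modulo $\mathbb Z$.*

Proof: Represent $x$ by $g\in G$, of order $m$. Choose a one-dimensional character $\chi$ with $\chi(g)=e^{2\pi ia/m}$, where $0<a<m$.

The union of $m$ copies of the loop $g$ bounds a planar surface $P$. The form on $H_1(P;\chi)$ has signature $\pm(m-2a)$, its definite parts having the standard dimensions $a-1$ and $m-a-1$. As $H_3(P\times Y;\chi)=H_1(P;\chi)\otimes H_2(Y)$, we get
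$$\rho_\chi(S^1\times Y)=\pm16(m-2a)/m .$$
This is not an integer, since $m$ is odd. $\Box$

## §2.4 The prime 2

**Proposition 2.4.1** *(i) There exists $z\in\Omega$ with $\delta(z)=\phi$.*

*(ii) If $f:\mathcal C(M)\to\mathcal C$ and $f':\mathcal C(M')\to\mathcal C$ are isometries, then $[M,f]-[M',f']=\kappa(x)$ for a unique $x\in G^{ab}$.*

Proof: (i) By Lemmas 2.2.1 and 2.2.2, the image of $\delta$ contains $2^k\phi$ for some $k$.

Now forget the action on $\mathcal C$. By Corollary 1.2.3, the resulting complex over $\mathbb Z$ is realized by a simply connected manifold $X$. This gives a map $X\to\tilde Q$ and a class in $\tilde\Omega$. Project that class to $\Omega$ and apply $\delta$. The result is the projection to $E(C)$ of the norm of $\phi$, which is $|G|\phi$. As $|G|$ is odd, $\phi$ lies in the image of $\delta$.

(ii) Let $z=[M,f]-[M',f']$. Passing to $G$-covers gives the transfer $\Omega\to\tilde\Omega$. On Thom spectra, transfer followed by projection induces multiplication by $|G|$ on homology, so it is a $2$-local equivalence. Every element of the kernel of the transfer therefore has odd order.

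By Corollary 1.2.3, the isometry $f'^{-1}f$, regarded over $\mathbb Z$, is induced by an orientation preserving diffeomorphism $\tilde M\to\tilde M'$. By the universal property of $u$, this diffeomorphism commutes up to homotopy with the maps to $\tilde Q$. So the transfer of $z$ is zero, and $z$ has odd order.

Also $\delta(z)=0$. By Lemmas 2.2.1 and 2.2.2, there is an $x$ such that $z-\kappa(x)$ is killed by a power of $2$. This element has odd order, so it vanishes. Lemma 2.3.1 shows that $x$ is unique. $\Box$

# Chapter 3. Manifolds

In this chapter we apply surgery to Proposition 2.4.1. We use freely that a $B$-manifold of dimension $n$ may be altered, by surgeries in its interior, to make its map to $B$ be $[n/2]$-connected [K].

## §3.1 Realizing complexes

By Proposition 2.4.1(i), Theorem A follows from the next statement.

**Theorem 3.1.1** *Let $z\in\Omega$ satisfy $\delta(z)=\phi$. Then there are a manifold $M$, bordant to $z$ over $BG$, and an isometry $\mathcal C(M)\to\mathcal C$. If $\mathcal C$ is simple, the isometry may be taken to be simple.*

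Proof: Represent $z$ by a $2$-connected map $N\to B$. Let $f:C_*(\tilde N)\to C$ be the corresponding chain map. We have $f\phi_Nf^*\simeq\phi$, so $s=\phi_Nf^*\phi^{-1}$ is a right homotopy inverse to $f$.

Let $k:F\to C_*(\tilde N)$ be the algebraic homotopy fibre of $f$. Then
$$(s,k):C\oplus F\to C_*(\tilde N)$$
is an equivalence, and $H_i(F)=0$ for $i\le1$.

With any coefficient module, $f_*$ is an isomorphism on $H_i$ for $i\le1$. From $f\phi_Nf^*\simeq\phi$ it follows that $f^*$ is an isomorphism on $H^i$ for $i\ge4$. So $H^i(F)$ vanishes for $i\ge4$, with any coefficients.

As $F$ has finite homotopy type, we may take it to be a two-term complex $F_3\to F_2$ of finitely generated free modules. If $C$ is based, we stabilize $F$ and choose its bases so that $(s,k)$ is simple.

We next kill $F$ geometrically. The images under $k$ of a basis of $F_2$ are $2$-cycles of $\tilde N$. Attach $3$-cells to $N$ along spheres representing them, obtaining $N'$.

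A basis of $F_3$ now determines $3$-cycles of $\tilde N'$. These are represented by spheres, since $\pi_3(\tilde N')\to H_3(\tilde N')$ is onto. Attach $4$-cells along these spheres, obtaining a finite complex $X$ and an inclusion $j:N\to X$.

By construction $C_*(\tilde X)$ is simply equivalent, under $C_*(\tilde N)$, to the cone of $k$. Thus $j_*k\simeq0$, and $j_*s$ is an equivalence, simple in the based case.

Let $e$ be a homotopy inverse to $j_*s$. Then $ej_*\simeq f$, as the two maps agree on both $C$ and $F$. So $e$ carries the duality class of $j_*[N]$ to $\phi$. Therefore $X$ is a finite Poincaré complex with fundamental class $j_*[N]$, and it is simple if $\mathcal C$ is.

The stable normal bundle of $N$ extends over the $3$-cells, because $w_2(N)$ equals $wf_*$ on $\pi_2(N)$ and so vanishes on their attaching maps. It extends over the $4$-cells because $\pi_3(BSO)=0$. Call the extension $\eta$. Since $j$ is onto on $\pi_2$, the class $w_2(\eta)$ equals $we_*$ on $\pi_2(X)$.

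Now $j$ is a degree one normal map. By (L1) it is normally bordant to a homotopy equivalence $h:M\to X$, which may be taken to be simple when $X$ is. As $w_2(M)=h^*w_2(\eta)$, the map $eh_*$ is the required isometry. $\Box$

Combining Theorems A and C gives a description of the possible second homotopy modules.

**Corollary 3.1.2** *Every algebraic $2$-complex $A$, with any invariant skew-symmetric form $\beta$ on $H_2(A)^*$, is realized as $(A,\beta)$ by a closed spin $5$-manifold. Every closed spin $5$-manifold with fundamental group $G$ arises in this way. In particular, the modules $\pi_2(M)$, for $M$ spin, are exactly the cokernels of these forms.* $\Box$

It makes no difference here whether $A$ itself is realized by a geometric $2$-complex.

## §3.2 Realizing isometries

Let $f:\mathcal C(M)\to\mathcal C(M')$ be an isometry. We apply Chapter 2 with $\mathcal C=\mathcal C(M')$. Let $q:M'\to Q$ correspond to the identity, and write
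$$[M,f]-[M',1]=\kappa(x).$$

Proof of Theorem B(i): There is a $B$-bordism $W$ from $M$ to $\partial_+W=M'\sqcup(S^1\times Y)$. When $x=0$ we take $\partial_+W=M'$. We may assume that $W\to B$ is $3$-connected.

Both $M$ and $W$ then map isomorphically to $Q$ on $\pi_1$ and $\pi_2$, so $(W,M)$ is $2$-connected. By Lefschetz duality, for every module $L$,
$$H^i(W,\partial_+W;L)\cong H_{6-i}(W,M;L)=0\qquad(i\ge4).\tag{2}$$

We lift the map $W\to Q$ through $q$. On $M'$ we use the identity. On $S^1\times Y$ the map factors through a loop, which lifts.

The homotopy fibre $\Phi$ of $q$ is $2$-connected. The obstructions to extending the lift therefore lie in the groups $H^{i+1}(W,\partial_+W;\pi_i\Phi)$ with $i\ge3$, and these vanish by (2). We obtain $r:W\to M'$, restricting to the identity on $M'$.

Put $h=r|_M$. Then $qh\simeq g_f$, so $h_*\simeq f$ by the universal property of $u$. Hence $h$ induces the identity on $G$ and a homology isomorphism of universal covers. It is a homotopy equivalence. $\Box$

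**Lemma 3.2.1** *Suppose that $f$ is simple and $x=0$. Then $\rho(M)-\rho(M')\in\Sigma(G)$. If this difference is zero, then $f$ is induced by a diffeomorphism.*

Proof: Take $W$ and $r$ as above. The pair $(W,M')$ is also $2$-connected.

The stable bundle $\nu_W-r^*\nu_{M'}$ is trivialized over $M'$. The obstructions to extending this trivialization lie in $H^i(W,M';\pi_iBSO)$. These groups vanish for $i\le2$ by connectivity, for $i=3$ because $\pi_3(BSO)=0$, and for $i\ge4$ by (2).

So $r$, with a suitable function $W\to[0,1]$, gives a degree one normal map $W\to M'\times[0,1]$. On the boundary it restricts to the identity and to the simple homotopy equivalence $h$. Let $\theta\in L_6^s(\Lambda)$ be its surgery obstruction.

The intersection forms of $M'\times[0,1]$ vanish. So the multisignature of $\theta$ is $(\mathrm{sign}_\alpha W)_\alpha$, which by (1) is $\pm(\rho(M)-\rho(M'))$. This proves the first claim.

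If the difference vanishes, then $\theta\in L_6(\mathbb Z)$ by (L2). We make $\theta$ zero by taking a connected sum, if necessary, with $S^3\times S^3$ framed to have Arf invariant one. Surgery relative to the boundary then turns $W$ into an $s$-cobordism, still mapping to $M'$. The $s$-cobordism theorem gives a diffeomorphism homotopic to $h$. $\Box$

Proof of Theorem B(ii): A diffeomorphism inducing $f$ is simple and preserves the orientation, and hence $\rho$.

Conversely, suppose that $f$ is simple and $\rho(M)=\rho(M')$. Then $\rho(\kappa(x))\equiv0$ modulo $\mathbb Z$, so $x=0$ by Lemma 2.3.1. Now apply Lemma 3.2.1. $\Box$

## §3.3 The values of $\rho$

Proof of Theorem B(iii): Let $\mathcal C$ be simple. By Theorem A, there is a simple isometry $f_0:\mathcal C(M_0)\to\mathcal C$. Put $z=[M_0,f_0]$.

For each $x\in G^{ab}$, apply Theorem 3.1.1 to $z+\kappa(x)$. We obtain a manifold $M_x$, realizing $\mathcal C$ by a simple isometry, with
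$$\rho(M_x)\equiv\rho(M_0)+\rho(\kappa(x))\pmod{\mathbb Z}.$$
By Lemma 2.3.1 these values are distinct modulo $\mathbb Z$. So they lie in distinct cosets of $\Sigma(G)$.

Let $M$ be any manifold realizing $\mathcal C$ by a simple isometry. By Proposition 2.4.1(ii), $\rho(M)\equiv\rho(M_x)$ modulo $\mathbb Z$ for some $x$. By the same proposition and Lemma 2.3.1, the manifolds $M$ and $M_x$ then define the same class in $\Omega$. Lemma 3.2.1 gives $\rho(M)\in\rho(M_x)+\Sigma(G)$.

Finally, by Wall's realization theorem, every element of $L_6^s(\Lambda)$ is the obstruction of a normal bordism from $M_x$ to a simple homotopy equivalent manifold. That manifold again realizes $\mathcal C$ by a simple isometry. By (1), every element of the coset occurs. $\Box$

## §3.4 Summary

For $G$ of odd order, the oriented homotopy types of closed $5$-manifolds with fundamental group $G$ correspond bijectively to the isometry classes of algebraic Poincaré $5$-complexes (Theorems A and B(i)). The diffeomorphism type is determined by the simple isometry class and $\rho$, whose values are described in Theorem B(iii). The duality map can be written as $\pm1$ on all six terms, with a skew form in the middle, exactly when $w_2$ vanishes on the torsion of $\pi_2$ (Theorem C).

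Some hypothesis on $G$ is necessary. There are four smooth manifolds homotopy equivalent to $\mathbb RP^5$ (see [HS]). The group of order $2$ has trivial Whitehead group and only real representations, so all four have simply isometric complexes and $\rho=0$. Theorem B(ii) therefore fails for this group. We make no claim for other groups of even order.
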